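# On the linearization of automorphisms of parabolic geometries

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

### 1.1. Normal forms at a fixed point

An isometry is linear in exponential coordinates centred at a fixed point. A conformal, projective or CR transformation need not be linear in any coordinates, and we study when this can happen. These three structures are *parabolic geometries*. Each is described by a Cartan connection on a principal $P$-bundle $\pi:\mathcal G\to M$, modelled on a flag manifold $G/P$ with base point $o$. Precise definitions are in Section 1.4.

**Definition 1.1 (holonomy).** Let $f$ be a germ of automorphism fixing $x\in M$, let $\hat f$ be its lift to $\mathcal G$, and let $b\in\pi^{-1}(x)$. The *holonomy* of $f$ is the element $h\in P$ such that $\hat f(b)=bh$. The holonomy of an infinitesimal automorphism vanishing at $x$ is the element $A\in\mathfrak p$ such that its time-$t$ map has holonomy $\exp(tA)$.

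Changing $b$ conjugates $h$ in $P$. The germ of $h$ at $o\in G/P$ is a natural candidate for a normal form of $f$. Frances and Melnick raised the problem of whether a conformal vector field is conjugate to its holonomy near a zero, and proved the following.

**Theorem 1.2 (Frances–Melnick [8]).** *On a connected real-analytic Lorentzian manifold of dimension at least $3$, a conformal vector field is analytically linearizable near each of its zeros, unless the manifold is conformally flat. In both cases it is locally conjugate to its holonomy.*

For Riemannian metrics see [7]. In signature $(p,q)$ with $p,q\ge2$, the paper [8] treats flows whose derivative at the fixed point is bounded. As far as we know, the general case has remained open.

Čap and Melnick [3] asked more broadly for which parabolic geometries a non-linearizable automorphism forces flatness. The known answers mostly concern *higher-order fixed points*, where the holonomy lies in $\exp\mathfrak p_+$ and $\mathfrak p_+$ is the nilradical of $\mathfrak p$. They cover projective structures [15], several further types [3], many geometries with $\mathfrak p_+$ abelian [14], and most torsion-free geometries when the holonomy lies in the deepest part of $\mathfrak p_+$ [11].

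We settle both problems in the analytic category, with no restriction on the holonomy.

**Theorem 1.3.** *Let $M$ carry a real-analytic parabolic geometry of type $(G,P)$. Let $f$ be a germ of automorphism fixing $x$, or a germ of infinitesimal automorphism vanishing at $x$.*

1. *The germ $f$ is analytically conjugate to its holonomy acting on $(G/P,o)$.*
2. *If $\mathfrak p$ is a maximal subalgebra of $\mathfrak g$ and the geometry is not flat, then $f$ is analytically linearizable.*

The curvature may vanish at $x$, and the connection need not be regular or normal. For smooth geometries we obtain the following.

**Theorem 1.4.** *Let $M$ carry a $C^\infty$ parabolic geometry with $\mathfrak p$ maximal, and let $f$ be as above.*

1. *Either $f$ is smoothly linearizable, or the curvature vanishes to infinite order over $x$.*
2. *Suppose that $\mathfrak p_+$ is abelian and that $f$ has holonomy $\exp X$ with $0\ne X\in\mathfrak p_+$. Then the geometry is flat on an open set whose closure contains $x$.*

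The second assertion extends the open-set flatness results of Melnick and Neusser [14] to every higher-order fixed point of every irreducible parabolic geometry. For general holonomy, flatness on an open set can fail: Section 4 gives a smooth conformal example.

The idea of the proof comes from Kloeckner's classification of equivariant fillings of the CR sphere [9]. He spreads a local conjugacy over the basin of a fixed point until its domain contains whole projective lines, and these rational curves then determine the surface. We spread the curvature along a single orbit converging to the fixed point. The closure of this orbit in the complexified model is a rational curve, which forces the curvature to degenerate.

Three other ingredients have antecedents. Comparing a flow with its holonomy along developed curves, and using the Jordan decomposition of the holonomy, are methods of [8]. Biswas and McKay [1] showed that rational curves make holomorphic Cartan geometries descend to a smaller base. The relation between such descent and the null space of the curvature is studied by Čap [2].

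### 1.2. A second-order equation

Maximality cannot be removed from Theorem 1.3(2). The equation
$$y''=(xy'-y)^3$$
defines a parabolic geometry on the space of triples $(x,y,p=y')$, modelled on the full flag manifold of $\mathrm{SL}_3(\mathbb R)$. It is a classical non-flat example, invariant under the linear action of $\mathrm{SL}_2(\mathbb R)$ on the plane. Equations with such shear symmetries are studied in [6].

The field $y\partial_x$ lifts to $y\partial_x-p^2\partial_p$. This lift vanishes on a line, while its linear part vanishes on a plane, so it is not linearizable.

Here the geometry descends to a projective structure on the plane, where the field is linear. Our proof shows that descent is the only source of such examples.

### 1.3. Reformulations

The subalgebra $\mathfrak p$ is maximal for conformal, projective, c-projective, almost quaternionic, almost Grassmannian, quaternionic contact and Levi-nondegenerate CR structures, and for $(2,3,5)$ distributions [4]. We single out two cases.

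**Corollary 1.5.** *Let $(M,g)$ be a connected real-analytic pseudo-Riemannian manifold of dimension at least $3$ and of any signature. If $g$ is not conformally flat, then every conformal germ fixing a point, and every conformal vector field near a zero, is analytically linearizable.*

Non-flat metrics can admit essential conformal transformations (see for instance [13]), so "linearizable" cannot be replaced by "isometric for some metric in the conformal class".

**Corollary 1.6.** *Let $(M,x)\subset\mathbb C^{n+1}$ be a germ of real-analytic Levi-nondegenerate hypersurface of any signature, not equivalent to a hyperquadric. Every germ of biholomorphism preserving $(M,x)$ is holomorphically linearizable.*

This corollary concerns one automorphism at a time. The whole stability group can be linearized simultaneously in the strictly pseudoconvex case [12], but not in general [5].

### 1.4. Parabolic geometries

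Let $G$ be a real semisimple Lie group and $P$ a closed subgroup whose Lie algebra $\mathfrak p$ is a proper parabolic subalgebra of $\mathfrak g$. A *parabolic geometry* on a connected manifold $M$ is a principal $P$-bundle $\pi:\mathcal G\to M$ with a $\mathfrak g$-valued $1$-form $\omega$ such that:

- $\omega$ is an isomorphism on each tangent space;
- $\omega$ reproduces the generators of the $P$-action;
- $R_p^*\omega=\mathrm{Ad}(p^{-1})\omega$ for all $p\in P$.

An *automorphism* is a bundle automorphism preserving $\omega$.

For $\xi\in\mathfrak g$, let $D_\xi$ be the vector field $\omega^{-1}(\xi)$. The *curvature* $\kappa:\mathcal G\to W_0=\mathrm{Hom}(\Lambda^2\mathfrak g,\mathfrak g)$ is defined by
$$[D_\xi,D_\eta]=D_{[\xi,\eta]-\kappa(\xi,\eta)}.\tag{1}$$
It satisfies $\kappa(\mathfrak p,\cdot)=0$. The geometry is *flat* if $\kappa=0$.

Put $W_{r+1}=\mathrm{Hom}(\mathfrak g,W_r)$, and define $\kappa^r:\mathcal G\to W_r$ by
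$$\kappa^0=\kappa,\qquad \kappa^{r+1}(\xi)=D_\xi\kappa^r .$$
These functions are invariant under automorphisms and satisfy $\kappa^r(bp)=p^{-1}\cdot\kappa^r(b)$. Hence the holonomy at $b$ fixes every $\kappa^r(b)$. It will be important that each $W_r$ is a representation of the whole group $\mathrm{Aut}(\mathfrak g)$.

## 2. Dynamics of unipotent flows on flag manifolds

We need to know when a fixed point of a unipotent flow attracts a non-constant orbit. In this section $\mathfrak q$ is a proper parabolic subalgebra of $\mathfrak g$, and $X\in\mathfrak q$ is a non-zero ad-nilpotent element.

### 2.1. Description of the grading elements

The nilradical $\mathfrak q_+$ is the orthogonal of $\mathfrak q$ for the Killing form $\langle\,,\rangle$. Set
$$\mathcal A(\mathfrak q)=\{E\in\mathfrak g:\ \langle E,A\rangle=\operatorname{tr}(\operatorname{ad}A|_{\mathfrak q_+})\text{ for all }A\in\mathfrak q\}.$$
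This is an affine space directed by $\mathfrak q_+$. It is preserved by every automorphism of $\mathfrak g$ that preserves $\mathfrak q$.

Its complexification contains the Killing dual of the sum of the roots of $\mathfrak q_+$, and is a single orbit of $\exp\mathfrak q_{+,\mathbb C}$. So for $E\in\mathcal A(\mathfrak q)$ the operator $\operatorname{ad}E$ is diagonalizable over $\mathbb R$, and $\mathfrak q$ is the sum of its eigenspaces with non-negative eigenvalue. The sum $\mathfrak m_E$ of the other eigenspaces is a complement of $\mathfrak q$.

Let $G_{\mathbb C}$ be the adjoint group of $\mathfrak g_{\mathbb C}$, let $Q$ be the normalizer of $\mathfrak q_{\mathbb C}$, and let $F=G_{\mathbb C}/Q$, with base point $y_0$. Put $d=\dim\mathfrak q_+$, and let $v$ span $\Lambda^d\mathfrak q_+$. Then $F$ is the orbit of $y_0=[v]$ in $\mathbb P(\Lambda^d\mathfrak g_{\mathbb C})$, and
$$Av=\operatorname{tr}(\operatorname{ad}A|_{\mathfrak q_+})\,v\qquad(A\in\mathfrak q).$$
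In particular $Xv=0$.

By the Jacobson–Morozov theorem there is a homomorphism $\rho:\mathrm{SL}_2(\mathbb C)\to G_{\mathbb C}$ whose derivative sends the standard upper triangular nilpotent matrix to $X$. Write $\lambda(\tau)=\rho(\operatorname{diag}(\tau,\tau^{-1}))$. A vector has *weight* $j$ if $\lambda(\tau)$ multiplies it by $\tau^j$. Thus $X$ raises weights by $2$.

Decompose $v=\sum_{j\ge k}v_j$ by weight, with $v_k\ne0$. Each $v_j$ is killed by $X$, so $k\ge0$. There are two cases.

### 2.2. Points of weight zero

Suppose $k=0$. Then $v_0$ is fixed by $\mathrm{SL}_2(\mathbb C)$. Choose an invariant linear form $\ell$ with $\ell(v_0)=1$. It vanishes on non-zero weights, so $\ell(v)=1$.

Define $E\in\mathfrak g_{\mathbb C}$ by $\langle E,A\rangle=\ell(Av)$ for all $A\in\mathfrak g_{\mathbb C}$. Then $E$ lies in the complexification of $\mathcal A(\mathfrak q)$, and
$$\langle[X,E],A\rangle=-\ell(XAv-AXv)=0 .$$
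The real part of $E$ is therefore an element of $\mathcal A(\mathfrak q)$ that commutes with $X$.

### 2.3. Points of positive weight

Suppose $k>0$. The point
$$y_1=[v_k]=\lim_{\tau\to0}\lambda(\tau)y_0$$
of $F$ is fixed by the upper triangular group, but not by $\mathrm{SL}_2(\mathbb C)$. Its orbit gives a non-constant equivariant map $c:\mathbb{CP}^1\to F$ with $c(\infty)=y_1$. We deform $c$ so that it passes through $y_0$ and remains equivariant under the flow of $X$.

The bundle $c^*TF$ is generated by its global sections, so its first cohomology vanishes. Hence the space of holomorphic maps $\mathbb{CP}^1\to F$ is smooth at $c$, with tangent space $U=H^0(c^*TF)$ [10, II.1.7].

The group $\mathrm{SL}_2(\mathbb C)$ acts on this space by $(a\cdot u)(z)=\rho(a)u(a^{-1}z)$, and fixes $c$. Averaging a chart over $\mathrm{SU}(2)$ gives a holomorphic chart centred at $c$, with values in $U$, in which $\mathfrak{sl}_2(\mathbb C)$ acts linearly. Likewise, choose a chart centred at $y_1$, with values in $T=T_{y_1}F$, in which the circle $\{\lambda(\tau):|\tau|=1\}$ acts linearly.

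In these charts, the evaluation $u\mapsto u(\infty)$ is a holomorphic germ $e:(U,0)\to(T,0)$. It commutes with the circle and intertwines the vector fields generated by $X$. Its differential $de_0$ is onto, and we denote its kernel by $K$.

Subscripts such as $U_{\ge1}$ denote sums of weight spaces. Equivariance of Taylor series under the circle shows that $e$ maps $U_{\ge1}$ into $T_{\ge1}$. It also shows that $\lambda(\tau)y_0\in T_{\ge1}$ for small $\tau$.

We claim that
$$X(K_{\ge1})=K_{\ge3}.\tag{2}$$
Let $\sigma$ be a non-zero section of $\mathcal O(1)$ vanishing at $\infty$. It has weight $1$ and is killed by $X$. Multiplication by $\sigma$ identifies the $\mathrm{SL}_2(\mathbb C)$-module $K'=H^0(c^*TF\otimes\mathcal O(-1))$ with $K$. This identification commutes with $X$ and raises weights by $1$. In every finite-dimensional module, $X$ maps the weight space $j$ onto the weight space $j+2$ when $j\ge-1$. This proves (2).

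Choose a linear projection $\Pi:U_{\ge3}\to K_{\ge3}$, with kernel $S$, and consider the germ
$$\Phi:U_{\ge1}\to T_{\ge1}\times K_{\ge3},\qquad \Phi(w)=\bigl(e(w),\Pi(Xw)\bigr).$$
Since $de_0(U_{\ge1})=T_{\ge1}$, equation (2) shows that $\Phi$ is a submersion at $0$. For small $\tau\neq0$ there is therefore a small $w$ with $\Phi(w)=(\lambda(\tau)y_0,0)$.

We have $Xw\in S$. The vector field $X$ vanishes at $\lambda(\tau)y_0$, so $de_w(Xw)=0$. But $S\cap K=0$, so $de_0$ is injective on $S$, and so is $de_w$ for small $w$. Thus $Xw=0$.

The map $u_w$ represented by $w$ is therefore equivariant under the flow of $X$. It is non-constant because it is close to $c$. The map $u(z)=\lambda(\tau)^{-1}u_w(\tau^2z)$ has the same two properties, and $u(\infty)=y_0$.

We have proved the following alternative, whose first case also holds trivially when $X=0$.

**Lemma 2.1.** *Let $X\in\mathfrak q$ be ad-nilpotent. At least one of the following holds:*

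1. *$X$ commutes with an element of $\mathcal A(\mathfrak q)$;*
2. *there is a non-constant holomorphic map $u:\mathbb{CP}^1\to F$ with $u(\infty)=y_0$ and $u(z+t)=\exp(tX)u(z)$ for all $z,t\in\mathbb C$.*

## 3. Normal forms of automorphisms

We now prove Theorem 1.3 and the first part of Theorem 1.4. We first attach to the infinite jet of the curvature at $b$ a parabolic subalgebra $\mathfrak q\supset\mathfrak p$, and apply Lemma 2.1 to the unipotent part of the holonomy.

In the second case of that lemma, the curvature extends along the rational curve $u$, and must be constant there. This contradicts the definition of $\mathfrak q$. In the first case the holonomy preserves a complement of $\mathfrak q$, and exponential coordinates give the conjugacy.

Analyticity is used only in the last step.

### 3.1. The null space of the curvature

Fix $b\in\mathcal G$ and set
$$\mathfrak q=\mathfrak q(b)=\{\xi\in\mathfrak g:\ \kappa(\xi,\cdot)\text{ vanishes to infinite order at }b\}.$$

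**Lemma 3.1.** *The space $\mathfrak q$ is a parabolic subalgebra containing $\mathfrak p$. For $\xi\in\mathfrak q$ and every $r$, we have*
$$D_\xi\kappa^r=-\xi\cdot\kappa^r\tag{3}$$
*as an identity of Taylor series at $b$.*

*Proof.* We compute with Taylor series. By (1), $\xi$ lies in $\mathfrak q$ exactly when $[D_\xi,D_\eta]=D_{[\xi,\eta]}$ for all $\eta$. The Jacobi identity shows that such elements form a subalgebra. It contains $\mathfrak p$, so it is parabolic.

Bracketing (1), written for $\eta,\zeta$, with $D_\xi$ gives
$$D_\xi\kappa(\eta,\zeta)=\kappa([\xi,\eta],\zeta)+\kappa(\eta,[\xi,\zeta])-[\xi,\kappa(\eta,\zeta)].$$
This is (3) for $r=0$. The induction step is
$$D_\xi\kappa^{r+1}(\eta)=D_\eta D_\xi\kappa^r+D_{[\xi,\eta]}\kappa^r=-\xi\cdot\bigl(\kappa^{r+1}(\eta)\bigr)+\kappa^{r+1}([\xi,\eta]).\qquad\square$$

For $w\in W_r$, let $\iota_\xi w$ be obtained by inserting $\xi$ into the first argument of $\Lambda^2\mathfrak g$, leaving the $r$ derivative arguments free. Since the fields $D_\eta$ span the tangent bundle,
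$$\mathfrak q=\{\xi:\ \iota_\xi\kappa^r(b)=0\text{ for all }r\}.\tag{4}$$
Thus an automorphism of $\mathfrak g$ fixing all the $\kappa^r(b)$ preserves $\mathfrak q$. Parabolic subalgebras are self-normalizing, so
$$A\cdot\kappa^r(b)=0\text{ for all }r\quad\Longrightarrow\quad A\in\mathfrak q.\tag{5}$$

### 3.2. Extension along an orbit

**Proposition 3.2.** *Suppose that $\mathfrak q\ne\mathfrak g$. Let $X\in\mathfrak g$ be ad-nilpotent, with $X\cdot\kappa^r(b)=0$ for all $r$. Then $X$ commutes with an element of $\mathcal A(\mathfrak q)$.*

*Proof.* By (5), $X\in\mathfrak q$. It suffices to rule out a map $u$ as in Lemma 2.1(2), so suppose that one exists.

Put $s=1/z$. Near $s=0$, choose a holomorphic curve $\gamma(s)\in G_{\mathbb C}$ with $\gamma(0)=1$ and $\gamma(s)y_0=u(1/s)$. Set
$$\xi(s)=\gamma^{-1}\gamma',\qquad a(s)=\mathrm{Ad}(\gamma^{-1})X .$$
The flow of $X$ acts on the curve as $\partial_z=-s^2\partial_s$. Hence
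$$a'=-[\xi,a],\qquad a+s^2\xi\in\mathfrak q_{\mathbb C}.\tag{6}$$

We work with Taylor series at $b$ with complex coefficients, extending $D$ and $\kappa$ complex linearly. Let $\beta(s)$ be the formal solution of
$$\beta'=D_{\xi(s)}(\beta),\qquad\beta(0)=b.$$
Below, all functions on $\mathcal G$ are evaluated along $\beta(s)$. The subscripts of $D$ are treated as constants when differentiating on $\mathcal G$. By (6),
$$\kappa(\xi,a)=\kappa(\xi,a+s^2\xi)=0 .$$

*The symmetry propagates along $\beta$.* Consider the series $\nu^r(s)=D_{a(s)}\kappa^r$. By (1) and (6),
$$(\nu^r)'=D_\xi D_a\kappa^r-D_{[\xi,a]}\kappa^r=D_aD_\xi\kappa^r=\nu^{r+1}(\xi).$$
By (3), $\nu^r(0)=-X\cdot\kappa^r(b)=0$ for every $r$. If all the $\nu^r$ vanish to order $m$, the displayed equation shows that they all vanish to order $m+1$. So $\nu^r=0$ for every $r$.

Applying (3) to $a+s^2\xi$ now gives
$$0=D_a\kappa^r=-(a+s^2\xi)\cdot\kappa^r-s^2D_\xi\kappa^r.\tag{7}$$

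*The transported curvature is constant.* Put
$$w^r(s)=\gamma(s)\cdot\kappa^r(\beta(s)).$$
Then $(w^r)'=\gamma\cdot(\xi\cdot\kappa^r+D_\xi\kappa^r)$, and (7) becomes
$$-s^2(w^r)'=X\cdot w^r .$$
In the variable $z$, this is the equation that extends $w^r$ polynomially along the whole orbit, while $w^r$ is regular at $z=\infty$. We therefore expect $w^r$ to be constant.

Indeed, $X$ acts nilpotently on $W_r$, so $(s^2\partial_s)^Nw^r=0$ for some $N$. The operator $s^2\partial_s$ maps $s\mathbb C[[s]]$ injectively into itself. Hence $w^r$ is constant:
$$\kappa^r(b)=\gamma(s)\cdot\kappa^r(\beta(s)).\tag{8}$$

*The curve is constant.* Let $\eta\in\mathfrak q_{\mathbb C}$. By definition of $\mathfrak q$, we have $\iota_\eta\kappa^r(\beta(s))=0$ for all $r$. By (8),
$$\iota_{\mathrm{Ad}(\gamma(s))\eta}\,\kappa^r(b)=0\qquad\text{for all }r .$$
By (4), every Taylor coefficient of $\mathrm{Ad}(\gamma(s))\eta$ lies in $\mathfrak q_{\mathbb C}$. Since $\gamma$ is holomorphic, $\gamma(s)$ normalizes $\mathfrak q_{\mathbb C}$ for small $s$. So $u(1/s)=y_0$ for small $s$, a contradiction. $\square$

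**Proposition 3.3.** *Let $h$ be the holonomy at $b$ of a germ of automorphism of a smooth parabolic geometry. If $\mathfrak q\neq\mathfrak g$, then $\mathrm{Ad}(h)$ fixes an element of $\mathcal A(\mathfrak q)$.*

*Proof.* Write the Jordan decomposition in the real algebraic group $\mathrm{Aut}(\mathfrak g)$ as
$$\mathrm{Ad}(h)=h_s\exp(\operatorname{ad}X),$$
with $h_s$ semisimple, $X$ ad-nilpotent, and the two factors commuting. Since $h$ fixes all the $\kappa^r(b)$, so do both factors. In particular $X\cdot\kappa^r(b)=0$, and $h_s$ preserves $\mathfrak q$.

Let $V$ be the linear span of $\mathcal A(\mathfrak q)$, and let $V_0=V\cap\ker\operatorname{ad}X$. By Proposition 3.2, $V_0$ maps onto the line $V/\mathfrak q_+$. The semisimple operator $h_s$ preserves $V_0$ and acts trivially on this line. It therefore fixes a vector of $V_0\cap\mathcal A(\mathfrak q)$, and that vector is fixed by $\mathrm{Ad}(h)$. $\square$

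The same conclusion holds for an infinitesimal automorphism with holonomy $A$. For small $t\ne0$, the fixed space of $\mathrm{Ad}(\exp tA)$ is $\ker\operatorname{ad}A$. So a single element of $\mathcal A(\mathfrak q)$ is fixed by the whole flow.

### 3.3. Construction of the conjugacy

If $\mathfrak q\ne\mathfrak g$, let $\mathfrak m=\mathfrak m_E$, with $E$ given by Proposition 3.3. If $\mathfrak q=\mathfrak g$, let $\mathfrak m=0$. In either case the decomposition $\mathfrak g=\mathfrak m\oplus\mathfrak q$ is invariant under $\mathrm{Ad}(h)$.

Let $\varphi_\xi$ denote the time-one map of $D_\xi$, for small $\xi$. The map $\tilde f=R_{h^{-1}}\circ\hat f$ covers $f$, fixes $b$, and sends $D_\xi$ to $D_{\mathrm{Ad}(h)\xi}$. Therefore
$$\tilde f\bigl(\varphi_\eta\varphi_\xi(b)\bigr)=\varphi_{\mathrm{Ad}(h)\eta}\,\varphi_{\mathrm{Ad}(h)\xi}(b).\tag{9}$$

*Proof of Theorems 1.3(2) and 1.4(1).* If $\mathfrak p$ is maximal, then $\mathfrak q=\mathfrak g$ or $\mathfrak q=\mathfrak p$.

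In the first case the curvature vanishes to infinite order at $b$. If the geometry is analytic, it is then flat, because $M$ is connected.

In the second case $\xi\mapsto\pi(\varphi_\xi(b))$ is a chart from $(\mathfrak m,0)$ to $(M,x)$, as regular as the geometry. By (9), it conjugates $f$ to the linear map $\mathrm{Ad}(h)|_{\mathfrak m}$. $\square$

*Proof of Theorem 1.3(1).* By analyticity, $\kappa(\mathfrak q,\cdot)$ vanishes near $b$. The fields $D_\eta$, $\eta\in\mathfrak q$, therefore generate a local right action of the local group $\exp\mathfrak q$. This action extends that of $P$ near the identity.

Define an analytic local diffeomorphism $\Theta:(\mathcal G,b)\to(G,1)$ by
$$\Theta\bigl(\varphi_\eta\varphi_\xi(b)\bigr)=\exp\xi\,\exp\eta\qquad(\xi\in\mathfrak m,\ \eta\in\mathfrak q).$$
It commutes with the local right actions of $\exp\mathfrak q$. Hence it descends to an analytic local diffeomorphism $\theta:(M,x)\to(G/P,o)$.

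By (9), $\Theta\circ\tilde f=h\,\Theta\,h^{-1}$. Projecting to $G/P$ gives $\theta\circ f=h\circ\theta$. $\square$

For an infinitesimal automorphism, the charts above do not depend on time, so they conjugate the local flows.

Corollary 1.5 is the case $\mathfrak g=\mathfrak{so}(p+1,q+1)$ of Theorem 1.3(2).

*Proof of Corollary 1.6.* The CR structure has a canonical analytic parabolic geometry with $\mathfrak p$ maximal, which is flat exactly when $M$ is locally a hyperquadric [4]. We obtain an analytic parametrization $j:(T_xM,0)\to(M,x)$ with $dj_0=\mathrm{Id}$ and $f\circ j=j\circ df_x$.

The holonomy preserves the two eigenspaces of $\operatorname{ad}E$ in $\mathfrak m_E$. So $df_x$ preserves a real line $L$ complementary to the complex tangent hyperplane.

Extend $j$ holomorphically to a germ $T_xM\otimes\mathbb C\to\mathbb C^{n+1}$, and restrict it to the invariant subspace $T^{1,0}_xM\oplus(L\otimes\mathbb C)$. The differential of this restriction is an isomorphism. It is therefore a holomorphic chart in which $f$ is linear. $\square$

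## 4. Smooth examples

We now show that Corollary 1.5 fails for smooth metrics, even if conformal flatness is only required on some open set.

**Proposition 4.1.** *There is a $C^\infty$ metric of signature $(2,2)$ near $0\in\mathbb R^4$ whose Weyl tensor is non-zero on a dense set, and which has a conformal vector field with a non-linearizable zero at $0$.*

*Proof.* Consider
$$g_0=2\,du\,dv+2\,dx\,dy,\qquad Z=u^2\partial_u-xy\,\partial_v+(u+1)x\,\partial_x+(u-1)y\,\partial_y .$$
A direct computation gives $\mathcal L_Zg_0=2u\,g_0$. Near the origin $Z$ vanishes on a line, while its linear part vanishes on a plane. So $Z$ is not linearizable.

Let $C$ be the open cube of half-side $1/2$ centred at $0$. Let $\mathcal H$ be the Fréchet space of smooth symmetric $2$-tensors $k$ on $C$ satisfying $\mathcal L_Zk=2uk$. The field $Z$ is conformal for every metric $g_0+k$ with $k\in\mathcal H$.

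Fix $m\in C$ with $x(m)y(m)\ne0$. Along an orbit in $C$, each of $u,v,|x|,|y|$ is monotone. Moreover $|x|$ grows and $|y|$ decays at exponential rate at least $1/2$. Orbits passing near $m$ therefore spend a uniformly bounded time in $C$, and each meets the hypersurface $\{x=x(m)\}$ at most once.

It follows that the orbits through a small compact neighbourhood of $m$ in this hypersurface fill a closed subset of $C$. We can thus cut off initial data on the hypersurface, solve $\mathcal L_Zk=2uk$ along orbits, and extend by zero. Hence every germ of solution at $m$ is the germ of an element of $\mathcal H$.

Choose a totally null plane in $T_m^*\mathbb R^4$. It contains a non-zero covector annihilating $Z(m)$. We can therefore find a local first integral $\psi$ with $\psi(m)=0$, and a local $1$-form $\alpha$ with $\mathcal L_Z\alpha=u\alpha$, such that $d\psi_m$ and $\alpha_m$ span this plane.

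The germ $k_m=\psi^2\alpha\otimes\alpha$ is a solution, and its $1$-jet at $m$ is zero. The curvature tensor of $g_0+k_m$ at $m$ is a non-zero multiple of $(d\psi\wedge\alpha)^{\otimes2}$. This tensor is trace-free, so the Weyl tensor at $m$ is non-zero.

Let $\mathcal H_0\subset\mathcal H$ be the open set of those $k$ for which $g_0+k$ has signature $(2,2)$ on the closed cube of half-side $1/4$, and take $m$ in this smaller cube. Along any affine line in $\mathcal H$ through an extension of $k_m$, the Weyl tensor at $m$ is a non-zero rational function of the parameter. So its non-vanishing is an open and dense condition in $\mathcal H_0$. Baire's theorem, applied to a countable dense set of points $m$, completes the proof. $\square$

By Theorem 1.4(1), the curvature of this metric vanishes to infinite order at the origin. The field $Z$ is still conjugate to a conformal field of the flat model, since only the metric was changed. This leaves a question: is every germ of automorphism of a smooth parabolic geometry smoothly conjugate to its holonomy?

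## Appendix: higher-order fixed points

We prove Theorem 1.4(2). Here an open set of real orbits stays near the fixed point, and it replaces the complex orbit used in Section 3.

Since $\mathfrak p_+$ is abelian, there is a grading
$$\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1,\qquad \mathfrak p=\mathfrak g_0\oplus\mathfrak g_1,\qquad\mathfrak p_+=\mathfrak g_1 .$$
Complete $X$ to an $\mathfrak{sl}_2$-triple $(X,H,Y)$ with $H\in\mathfrak g_0$ and $Y\in\mathfrak g_{-1}$.

As $\mathfrak g_1\subset\ker\operatorname{ad}X$, the eigenvalues of $\operatorname{ad}H$ on $\mathfrak g_1$ are non-negative. By duality, those on $\mathfrak g_{-1}$ are non-positive. Give $\mathfrak g_{-1}$ a Euclidean norm for which the eigenspaces are orthogonal, and identify it with an open subset of $G/P$ by $\zeta\mapsto\exp(\zeta)o$.

**Paths that stay short.** Fix $\varepsilon>0$. For $t\ge0$, put $d=1+\varepsilon t$ and $d^H=\exp((\log d)H)$. A computation in $\mathrm{SL}_2(\mathbb R)$ gives
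$$\exp(tX)\exp(\varepsilon Y)=\exp(\varepsilon Y/d)\;d^H\exp(tX/d).$$
Thus, for small $\zeta\in\mathfrak g_{-1}$,
$$\exp(tX)\cdot(\varepsilon Y+\zeta)=\varepsilon Y/d+\mathrm{Ad}(d^H)\bigl(\exp(tX/d)\cdot\zeta\bigr).\tag{10}$$
Here $t/d\in[0,1/\varepsilon]$, and $\mathrm{Ad}(d^H)$ does not increase norms on $\mathfrak g_{-1}$.

Let $\alpha_\eta$ be the broken line from $0$ to $\varepsilon Y$ to $\varepsilon Y+\eta$, and put $h=\exp X$. The map $h^k$ sends the first segment monotonically into itself. By (10), for $\eta$ small enough in terms of $\varepsilon$, all the paths $h^k\alpha_\eta$, $k\ge0$, lie in $\mathfrak g_{-1}$ and have length at most
$$\varepsilon|Y|+C(\varepsilon)|\eta| .$$

**Transport of the curvature.** Choose $\delta>0$ and a compact neighbourhood $\mathcal K$ of $b$ in the domain of $\hat f$ with the following property. For every path $\alpha:[0,1]\to\mathfrak g_{-1}$ starting at $0$ and of length at most $\delta$, the solution $\hat\alpha$ of
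$$\omega(\hat\alpha')=\alpha',\qquad\hat\alpha(0)=b$$
exists and stays in $\mathcal K$. For such a path, put
$$w^r(\alpha)=\exp(\alpha(1))\cdot\kappa^r(\hat\alpha(1)).$$
For each $r$, these vectors form a bounded set.

Suppose that $\alpha$ and $\alpha_1=h\alpha$ are both such paths. Write $h\exp\alpha=\exp(\alpha_1)\,p$, where $p$ is a path in $P$ starting at $h$. The paths $\hat f\circ\hat\alpha$ and $\hat\alpha_1p$ both start at $bh$, and $\omega$ takes the value $\alpha'$ on both their velocities. They are therefore equal, and so
$$w^r(h\alpha)=h\cdot w^r(\alpha).$$

**Conclusion.** Take $\varepsilon$ small, and then $\eta$ small, so that all the paths $h^k\alpha_\eta$ have length at most $\delta$. The sequence $\exp(kX)\cdot w^r(\alpha_\eta)$ is bounded and polynomial in $k$. Hence $X\cdot w^r(\alpha_\eta)=0$ for every $r$.

Put $\zeta=\varepsilon Y+\eta$ and $b'=\hat\alpha_\eta(1)=\varphi_\eta\varphi_{\varepsilon Y}(b)$. Then $A=\mathrm{Ad}(\exp(-\zeta))X$ annihilates every $\kappa^r(b')$. By (5), $A\in\mathfrak q(b')$.

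The $\mathfrak g_{-1}$-component of $A$ is $\frac12[\zeta,[\zeta,X]]$. It equals $-\varepsilon^2Y$ when $\eta=0$, so it is non-zero for small $\eta$. Thus $\mathfrak q(b')\ne\mathfrak p$. By maximality $\mathfrak q(b')=\mathfrak g$, and $\kappa(b')=0$.

As $\eta$ varies, the points $\pi(b')$ fill a neighbourhood of $\pi(\varphi_{\varepsilon Y}(b))$. The latter point tends to $x$ as $\varepsilon\to0$. The union of these neighbourhoods is the required open set. $\square$
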